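\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\gC}{\mathcal C}
\newcommand{\gM}{\mathcal M}
\newcommand{\gN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\te}{\otimes}
\newcommand{\ep}{\epsilon}
\newcommand{\bfd}{\mathbf d}
\newcommand{\bfz}{\mathbf z}
\newcommand{\bfy}{\mathbf y}
\DeclareMathOperator{\Tor}{Tor}
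\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The cone of Betti numbers and homology of free complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to scalar multiple, which graded Betti numbers and which
Hilbert functions of homology modules occur together for a bounded free
complex over a polynomial ring. The field and the number of variables are
arbitrary. The data of any complex is a finite positive combination of
explicit pure tables, indexed by a degree sequence and a root sequence, and
a multiple of each pure table comes from a complex.

As a consequence we describe the cone of triples consisting of the Betti
table, the Hilbert function and the local cohomology table of a graded
module. We also obtain the cone of Betti tables over an exterior algebra.

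The extremal complexes and the inequalities come from one construction, a
complex whose homology counts families of disjoint lattice paths.
\end{abstract}

\maketitle

\section*{Introduction}

Suppose the graded Betti numbers of a free complex over
$S=\kk[x_1,\ldots,x_n]$ are given. What can the Hilbert functions of its
homology be? And if the complex resolves a module, what can the local
cohomology of this module be?

Boij--S\"oderberg theory studies such invariants up to scalar multiple, and so
far it has described them one at a time. The conjectures of M.~Boij and
J.~S\"oderberg \cite{BS} on Betti tables of Cohen--Macaulay modules were proved
by D.~Eisenbud and F.-O.~Schreyer \cite{ES}, after the first construction of
pure resolutions in \cite{EFW}. The result was extended to all modules in
\cite{BS2}, and by Eisenbud and D.~Erman \cite{EE} to complexes with conditions
on the codimensions of their homology. On the cohomology side, \cite{ES} covers
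vector bundles, and \cite{ES3} writes the table of a coherent sheaf as an
infinite series. A.~De Stefani and I.~Smirnov \cite{DS} found the cone of local
cohomology tables in dimension at most two, and \cite{CD,Me} treat special
classes of modules in higher dimension.

In \cite{FlTr} and \cite{FlZip} G.~Fl{\o}ystad asked for the \emph{joint}
behaviour of three invariants of a graded free complex: its Betti numbers $B$,
the Hilbert functions $H$ of its homology, and the Hilbert functions $C$ of the
homology of its dual. He made precise conjectures for the analogous problems on
squarefree complexes and on complexes of sheaves. Here we take up the question
for graded complexes itself. We find the cone of pairs $(B,H)$ for all
complexes, and the cone of triples $(B,H,C)$ for all modules.

\medskip
\noindent{\bf The cone of Betti numbers and homology.}
As in \cite{FlZip}, a regularity condition makes the problem finite. Fix
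$R\ge n$. Let $\gC_R$ be the class of bounded minimal free complexes $F$ such
that all generators of $F$, and of the minimal free resolutions of the modules
$H_i(F)$, have degrees in $[0,R]$. Every bounded minimal free complex has a
twist lying in some $\gC_R$.

A \emph{type} consists of degrees $\bfd=(d_0<\cdots<d_m)$ and roots
$\bfz=(z_1<\cdots<z_m)$, all in $[0,R]$. It is \emph{balanced} if
\begin{equation}\label{eq:bal}
d_t\le z_t\quad(1\le t\le m),\qquad z_t+n\le d_{t+n-1}\quad(1\le t\le m-n).
\end{equation}
To a type we attach a table $\pi(\bfd,\bfz)$ of binomial determinants
(Definition \ref{def:pure}). It prescribes the Betti numbers and the homology
of a complex
\[ S(-d_0)^{\beta_0}\leftarrow S(-d_1)^{\beta_1}\leftarrow\cdots\leftarrow
S(-d_m)^{\beta_m}. \]
When $z_m\le R-n+1$, the $t$'th homology lives in the degrees strictly between
$z_t$ and $z_{t+1}$. Larger roots govern the Krull dimensions of the homology.
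These tables thus combine the features of pure resolutions and of supernatural
bundles.

\begin{theoremA}
Let $\kk$ be any field. For every balanced type, a positive multiple of
$\pi(\bfd,\bfz)$ is the data $(B,H)$ of a complex in $\gC_R$. Conversely, the
data $(B,H)$ of any complex in $\gC_R$ is a finite positive rational
combination of homological shifts of these tables. These shifts span precisely
the extremal rays of the cone generated by $\gC_R$.
\end{theoremA}

Theorem \ref{thm:cone} also gives defining inequalities for the cone, and its
proof is a greedy algorithm for the decomposition.

\medskip
\noindent{\bf Modules.}
Duals of resolutions span a face of this cone, and for them $(B,H)$ carries all
three invariants of the module.

\begin{theoremB}
Consider the graded modules whose dualized minimal free resolution lies in
$\gC_R$. The cone generated by their triples
\[ (\text{Betti table, Hilbert function, local cohomology table}) \]
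is rational polyhedral. Its extremal rays are given by modules with pure
resolutions, corresponding to the types with $m\le n$ and $d_t\le z_t$ for
$1\le t\le m$.
\end{theoremB}

Linear complexes span another face. It is the cone of Betti tables of the
(generally infinite) resolutions over an exterior algebra, see Theorem
\ref{thm:ext}. We do not determine the cone of triples $(B,H,C)$ for arbitrary
complexes. Remark \ref{rem:triple} shows that it is not spanned by triples which
are pure in all three invariants.

\medskip
\noindent{\bf Complexes from lattice paths.}
Given sources and sinks in a planar grid, we construct a free complex whose
homology, modulo any initial segment of the variables, counts families of
disjoint paths. One placement of the sinks gives the extremal complexes. A second
placement gives dual complexes, and tensoring with these yields the
inequalities.

The construction is a flagged version of the functor which A.~Zelevinsky
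\cite{Ze} used to realize the Jacobi--Trudi identity. S.~Sam and K.~VandeBogert
\cite{SV} have used that functor, and total positivity, to build pure resolutions
over quadrics. To cover all characteristics we work with a quantum group at a
transcendental parameter. Obtaining inequalities from truncated Euler
characteristics of a pairing is the method of \cite{ES,ES3,EE}, and the
language of matchings is that of \cite{FL}. The cyclic arrangement of our tables
is suggested by the cyclic symmetry of the nonnegative Grassmannian \cite{Po}.

\medskip
The sections have the following content.

\medskip
\noindent Section \ref{sec:tables} encodes the data $(B,H)$ in a finite table and
defines the pure tables.

\medskip
\noindent Section \ref{sec:paths} states the theorem on lattice paths and deduces
the existence of the extremal complexes.

\medskip
\noindent Section \ref{sec:dual} constructs the dual complexes.

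\medskip
\noindent Section \ref{sec:cone} derives the inequalities and proves Theorem A.

\medskip
\noindent Section \ref{sec:mod} treats modules over the polynomial ring and the
exterior algebra.

\medskip
\noindent Section \ref{sec:proof} proves the theorem on lattice paths.

\section{Tables of complexes}\label{sec:tables}

In this section we replace the Hilbert functions of the homology by finitely
many numbers, and we write down the pure tables.

\subsection{The basic setup}
Modules over $S$ are finitely generated and graded, and $n\ge1$. A \emph{free
complex} is a bounded minimal complex of such free modules, indexed
homologically. We write $F_i=\bigoplus_j S(-j)^{\beta_{ij}}$ and
$h_i(j)=\dim H_i(F)_j$. The shift $[s]$ raises homological degrees by $s$. Put
\[ r=R-n+1\ge 1,\qquad c(a)=\max(0,a-r)\quad\text{for } a\in[0,R], \]
so that $c(a)\le n-1$. Let $\nabla h(j)=h(j)-h(j-1)$.

\begin{definition}
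The \emph{table} of $F\in\gC_R$ consists of the numbers
\[ \beta_{ij}\quad\text{and}\quad \eta_{ia}=\nabla^{c(a)}h_i(a),
\qquad i\in\ZZ,\quad j,a\in[0,R]. \]
Its \emph{class} is the vector $b\in\QQ^{[0,R]}$ with
$b_j=\sum_i(-1)^i\beta_{ij}$.
\end{definition}

For $a\le r$ we have $\eta_{ia}=h_i(a)$. The number $\nabla^nh_i(j)$ is the
alternating sum of the Betti numbers of $H_i(F)$ in degree $j$, so it vanishes
for $j>R$. Newton's interpolation formula then gives
\begin{equation}\label{eq:tail}
h_i(j)=\sum_{k=0}^{n-1}\eta_{i,r+k}\binom{j-r}{k}\qquad(j\ge r).
\end{equation}
Hence the table and the data $(B,H)$ determine each other linearly. Let
\[ T(a,j)=\dim\kk[x_{c(a)+1},\ldots,x_n]_{a-j}. \]
Comparing Hilbert series we get
\begin{equation}\label{eq:euler}
\sum_i(-1)^i\eta_{ia}=\sum_jT(a,j)\,b_j .
\end{equation}

\begin{lemma}\label{lem:koszul}
Let $\kk$ be infinite and $F\in\gC_R$. After a general linear change of
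coordinates the following holds for all $i$ and all $a\in[0,R]$. The degree $a$
part of the Koszul complex $\Kos(x_1,\ldots,x_{c(a)};H_i(F))$ has homology only in
homological degree $0$, and this has dimension $\eta_{ia}$. In particular
$\eta_{ia}\ge0$.
\end{lemma}

\begin{proof}
Write $H^c_p$ for the $p$'th Koszul homology of $x_1,\ldots,x_c$ on $H_i(F)$.
General linear forms are filter regular, so $H^c_p$ has finite length for $p>0$.
We claim that $(H^c_p)_j=0$ for $p>0$ and $j\ge r+c$. For $c=n$ this holds by the
definition of $\gC_R$. Suppose it holds for $c+1$. The exact sequence
\[ (H^{c+1}_{p+1})_{j+1}\to (H^c_p)_j\xrightarrow{x_{c+1}}(H^c_p)_{j+1} \]
shows that $x_{c+1}$ is injective on $H^c_p$ in degrees $\ge r+c$. A module of
finite length with this property vanishes in those degrees. This proves the
claim, and the dimension is found by taking the Euler characteristic.
\end{proof}

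\subsection{Pure tables}
For a type $(\bfd,\bfz)$, where $m\ge0$, set $z_0=-\infty$ and $z_{m+1}=\infty$.

\begin{definition}\label{def:pure}
The \emph{pure table} $\pi(\bfd,\bfz)$ has, for $0\le t\le m$, the entries
\begin{align*}
\beta_{t,d_t}&=\bigl|\det\,(T(y,j))_{y\in\bfz,\ j\in\bfd\setminus\{d_t\}}\bigr|,\\
\eta_{t,a}&=\bigl|\det\,(T(y,j))_{y\in\bfz\cup\{a\},\ j\in\bfd}\bigr|
\qquad\text{for } z_t<a<z_{t+1}.
\end{align*}
All other entries are zero. The empty determinant is $1$.
\end{definition}

\begin{example}
Let $m\le n$ and $\bfz=(R-m+1,\ldots,R)$. Then $\eta_{ia}=0$ unless $i=0$ and
$a\le R-m$. By \eqref{eq:tail} the table describes a pure resolution of a
Cohen--Macaulay module of codimension $m$. This is the classical case.
\end{example}

\section{Lattice paths and pure complexes}\label{sec:paths}

We state our general existence theorem, and use it to realize the pure tables.
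We then show that only the balanced types are needed.

\subsection{Families of paths}
Consider the vertices $(c,y)\in[0,n]\times\ZZ$, where $c$ is the \emph{row} and $y$
the \emph{column}. A path may step down from $(c,y)$ to $(c-1,y)$, and if $c<n$ it
may step right from $(c,y)$ to $(c,y+1)$. A single vertex counts as a path. The
number of paths from $(n,d)$ to $(c,y)$ is $\dim\kk[x_{c+1},\ldots,x_n]_{y-d}$.
We shall use the lemma of Lindstr\"om and Gessel--Viennot \cite{Li,GV}: the
determinant of the matrix of path numbers between two lists of vertices is the
number of families of vertex disjoint paths joining them, each counted with the
sign of its permutation.

Fix \emph{sources} $(n,d_0),\ldots,(n,d_m)$ with $d_0<\cdots<d_m$. Also fix
distinct \emph{sinks} $P_t=(c_t,z_t)$, $1\le t\le m$, with $c_t<n$, numbered in
increasing lexicographic order. For a vertex $Q=(c,j)$, a \emph{$Q$-family} is
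a set of $m+1$ vertex disjoint paths which start at the sources and end, in some
order, at $Q,P_1,\ldots,P_m$. There is none if $Q$ is a sink. The \emph{index} of a
$Q$-family is $i_0+i_1+\cdots+i_m$, where:
\begin{itemize}
\item $i_0$ is the number of paths which step down from row $c$ to the left of $Q$;
\item for $t\ge1$, $i_t$ is the number of paths which meet row $c_t$ to the right of
$P_t$ and do not end at any of $P_{t+1},\ldots,P_m$.
\end{itemize}

Let $K=\kk(q)$ be the rational function field. The following is proved in
Section \ref{sec:proof}.

\begin{theorem}\label{thm:paths}
There is a $\ZZ^n$-graded free complex $X$ over $K[x_1,\ldots,x_n]$ with the
following property. For all $0\le c\le n$, all $i$ and all total degrees $j$,
\[ \dim_K H_i\bigl(X/(x_1,\ldots,x_c)X\bigr)_j \]
is the number of $(c,j)$-families of index $i$.
\end{theorem}

The case $c=n$ gives the Betti numbers of $X$, and $c=0$ gives its homology.

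\subsection{Existence of pure complexes}

\begin{proposition}\label{pro:exist}
For every type, a positive multiple of $\pi(\bfd,\bfz)$ is the table of a complex
in $\gC_R$ over $\kk$.
\end{proposition}

\begin{proof}
Let $V_a=(c(a),a)$, so $T(a,j)$ counts the paths from $(n,j)$ to $V_a$. Take $X$
from Theorem \ref{thm:paths}, with sources given by $\bfd$ and sinks
$P_t=V_{z_t}$. Put $X^c=X/(x_1,\ldots,x_c)X$ and $h^c_i(j)=\dim H_i(X^c)_j$.

\smallskip
1. Disjoint paths have the same left to right order in every row they share. A path
ending at $P_{t'}$ with $t'<t$ never gets to the right of $P_t$. So for $t\ge 1$ only
the path ending at $Q$ can contribute to $i_t$, and the index of a $Q$-family is the
number of paths to the left of that path. In other words, the index is $t$ when
$Q$ is joined to the source $(n,d_t)$.

If $a<a'$, then of two disjoint paths ending at $V_a$ and $V_{a'}$ the first is to
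the left of the second, as we see in row $c(a')$. Thus sources are joined to
vertices $V_a$ in an order preserving way, and no signs occur in the
Lindstr\"om--Gessel--Viennot lemma. It follows that $h^n_i(j)$ and $h_i^{c(a)}(a)$
are the entries $\beta_{ij}$ and $\eta_{ia}$ of $\pi(\bfd,\bfz)$.

\smallskip
2. Now let $Q=(c,j)$ with $j\ge r+c$. The difference column minus row increases by
one at each step. It is $<r$ at the sources and $\le r$ at the sinks. So the path to
$Q$ contains exactly one vertex $V_{r+k}=(k,r+k)$, with $c\le k\le n-1$, and after
this vertex it cannot meet the other paths. Cutting it there does not change the
index. Therefore
\[ h^c_i(j)=\sum_{k=c}^{n-1}h^k_i(r+k)\binom{j-c-r}{k-c}\qquad(j\ge r+c). \]
This gives $h_i^{c+1}(j)=\nabla h^c_i(j)$ for $j>r+c$. Hence
$h_i^{c(a)}(a)=\nabla^{c(a)}h_i^0(a)$, and the table of $X$ is $\pi(\bfd,\bfz)$.

\smallskip
3. Consider the long exact sequence of $0\to X^c(-1)\to X^c\to X^{c+1}\to0$. The
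equalities $h_i^{c+1}(j)=\nabla h^c_i(j)$ force it to break into short exact sequences
\[ 0\to H_i(X^c)_{j-1}\xrightarrow{x_{c+1}}H_i(X^c)_j\to H_i(X^{c+1})_j\to0
\qquad(j>r+c). \]
By induction on $c$, in degrees $\ge r+c$ the complex $\Kos(x_1,\ldots,x_c;H_i(X))$
has homology only in homological degree $0$, and this is $H_i(X^c)$. For $c=n$ we get
$\Tor_p(H_i(X),K)_j=0$ for all $p$ and all $j>R$. Thus $X\in\gC_R$.

\smallskip
4. It remains to pass from $K$ to $\kk$. By generic freeness there is a ring
$A=\kk[q,1/g]$ over which $X$ and the minimal resolutions of its homology modules
are defined, and over which the homology modules and the cokernels of all
differentials are free. Reducing modulo a maximal ideal of $A$, we get a complex in
$\gC_R$ with the same table over a finite extension $\kk'$ of $\kk$. Restricting
scalars to $\kk$ multiplies the table by $[\kk':\kk]$.
\end{proof}

The table $\pi(\bfd,\bfz)$ is nonzero exactly when the matrix
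$(T(y,j))_{y\in\bfz,j\in\bfd}$ has rank $m$. In this case \eqref{eq:euler} shows that
its class $b$ spans the kernel of this matrix, and that its entries are
\begin{equation}\label{eq:entries}
\beta_{t,d_t}=|b_{d_t}|,\qquad \eta_{t,a}=\Bigl|\sum_jT(a,j)b_j\Bigr|
\quad(z_t<a<z_{t+1}).
\end{equation}

\subsection{Balanced types}
Condition \eqref{eq:bal} plays the role of the balancing condition of \cite{FlTr}.
It is a discrete form of the Schoenberg--Whitney condition for splines.

\begin{lemma}\label{lem:bal}
a. If $(\bfd,\bfz)$ is balanced, all entries $\beta_{t,d_t}$ of $\pi(\bfd,\bfz)$ are
nonzero. If $\beta_{0,d_0}$ and $\beta_{m,d_m}$ are nonzero, the type is balanced.

b. Every nonzero pure table is a positive multiple of a shift of a pure table of
balanced type.
\end{lemma}

\begin{proof}
a. We claim that sources in columns $s_1<\cdots<s_m$ can be joined to
$V_{z_1},\ldots,V_{z_m}$ by disjoint paths if and only if $s_t\le z_t$ for all $t$ and
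$z_t+n\le s_{t+n}$ for $t\le m-n$. Part a. follows by applying this to the sequences
$\bfd\setminus\{d_u\}$, for which $s_t\in\{d_{t-1},d_t\}$.

Let $y_t(c)$ be the last column of the $t$'th path in row $c$. The conditions on
these numbers are $y_t(c)\le y_t(c-1)$, and $y_t(c-1)<y_{t+1}(c)$ whenever both paths
reach row $c-1$. Clearly $s_t\le z_t$ is necessary. If $t\le m-n$ and $0\le u\le n$,
then $z_{t+u}\le r+u-1$, so path $t+u$ reaches row $\max(0,u-1)$. Hence
\[ z_t=y_t(0)<y_{t+1}(1)<\cdots<y_{t+n}(n)=s_{t+n}. \]
Conversely, put $s_t=\infty$ for $t>m$ and $y_t(c)=\min(z_t,\ s_{t+n-c}-n+c)$. These
numbers satisfy the conditions, and $y_t(n)=s_t$. Also $y_t(c(z_t))=z_t$. When
$c(z_t)=0$ this is the hypothesis, and otherwise it follows from
$m-t\le R-z_t=n-1-c(z_t)$.

b. We use induction on $m$. Suppose $\pi(\bfd,\bfz)\ne0$ and $\beta_{0,d_0}=0$. Then
some family counted by $\beta_{u,d_u}$, $u>0$, joins $(n,d_0)$ to $V_{z_1}$. Deleting
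this path shows that $\pi'=\pi(\bfd\setminus\{d_0\},\bfz\setminus\{z_1\})$ is nonzero.
The classes of the two tables lie in the same one-dimensional kernel, so they are
proportional. Moreover $\pi(\bfd,\bfz)$ has $\eta_{0,a}=0$ for all $a$, since a complex
realizing it is zero in homological degree $0$. By \eqref{eq:entries} it is a positive
multiple of $\pi'[1]$. If $\beta_{m,d_m}=0$ we delete $d_m$ and $z_m$ in the same way,
with no shift. If neither vanishes, part a. applies.
\end{proof}

\section{Dual complexes}\label{sec:dual}

In this section the ground field is $K$. For a $\ZZ^n$-graded complex $G$ we relate
$(M\te_SG)_R$ to the Koszul complexes of Lemma \ref{lem:koszul}. Then we construct
complexes $G$ for which this relation is as simple as possible.

\subsection{A filtration}
Let $G$ be a $\ZZ^n$-graded free complex generated in total degrees $\ge0$. We write
$(G)_j$ for its part of total degree $j$, a complex of vector spaces. For
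$a\in[0,R]$ let $\Psi_a(G)$ be the part of total degree $R-a$ of the quotient of $G$
by the \emph{last} $\min(R-a,n)$ variables.

\begin{lemma}\label{lem:filt}
Let $M$ be a graded module which vanishes in negative degrees. Then $(M\te_SG)_R$ is
quasi-isomorphic to a finite dimensional filtered complex whose associated graded
complex is quasi-isomorphic to
\[ \bigoplus_{a=0}^R\Kos(x_1,\ldots,x_{c(a)};M)_a\te_K\Psi_a(G). \]
\end{lemma}

\begin{proof}
Resolving the diagonal, we replace $M\te_SG$ by
$M\te_K\bigwedge(\xi_1,\ldots,\xi_n)\te_KG$, the Koszul complex of the elements
$x_i\te1-1\te x_i$. Its degree $R$ part is the sum of the spaces
\[ M_{R-|J|-|\alpha|}\te\xi_J\te G_\alpha,\qquad \alpha\in\ZZ^n,\quad J\subseteq[1,n], \]
where $|\alpha|=\sum\alpha_i$. Let $\ep_i$ be the unit vectors and
$\ep_J=\sum_{i\in J}\ep_i$. We view $(\alpha,J)$ as the cube with vertices
$\alpha+\ep_{J'}$, $J'\subseteq J$. The differential of $G$ preserves the cube. The
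operator $x_i\te1$ leads to the facet $(\alpha,J\setminus i)$, and $1\te x_i$ to the facet
$(\alpha+\ep_i,J\setminus i)$.

Define $f(\theta)=\sum_ii\theta_i+|\theta|^2/2-n|\theta|$ on $\ZZ^n$, so that
\[ f(\theta+\ep_i)-f(\theta)=i+|\theta|-n+\tfrac12 . \]
A vertex $\theta=\alpha+\ep_{J'}$ is a local maximum of $f$ on the cube if and only if
\begin{equation}\label{eq:max}
i>n-|\theta|\ \text{ for } i\in J',\qquad i<n-|\theta|\ \text{ for } i\in J\setminus J'.
\end{equation}
There is only one such vertex. Indeed, two solutions $J'\neq J''$ would be upper
segments of $J$, say $J'\subset J''$ with $|J''\setminus J'|=p$. If $\theta$ is the vertex
given by $J'$, the $p$ elements of $J''\setminus J'$ would lie strictly between
$n-|\theta|-p$ and $n-|\theta|$, which is impossible.

Filter the complex by the maximum of $f$ on the cube. A facet has the same maximum if it
contains the maximal vertex, and a smaller one otherwise. So the associated graded
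complex is a direct sum of blocks, one for each maximal vertex $\theta$. By
\eqref{eq:max} the block of $\theta$ is
\[ \Kos(x_i: i<n-|\theta|;\,M)_{R-|\theta|}\te_K\Kos(x_i: i>n-|\theta|;\,G)_\theta . \]
It vanishes unless $0\le|\theta|\le R$. For $|\theta|=R-a$ the first Koszul complex is on
the first $c(a)$ variables, and the second is on the last $\min(R-a,n)$ variables. As
$G$ is free, the sum of the second factors over these $\theta$ is quasi-isomorphic to
$\Psi_a(G)$.
\end{proof}

\subsection{The construction}

\begin{proposition}\label{pro:dual}
Let $A,J\subseteq[0,R]$ with $|A|=|J|+1$, and suppose the matrix
$(T(a,j))_{a\in A,j\in J}$ has rank $|J|$. Then there is a nonzero $\ZZ^n$-graded free
complex $G$, generated in total degrees in $[0,R]$, such that for $a,j\in[0,R]$:

a. $\Psi_a(G)$ is exact if $a\notin A$. If $a\in A$ it has homology only in homological
degree $\#\{a'\in A: a'>a\}$.

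b. $(G)_{R-j}$ is exact if $j\in J$. If $j\notin J$ it has homology only in homological
degree $\#\{j'\in J:j'>j\}$.
\end{proposition}

\begin{proof}
Put $A'=R-A$, $J'=R-J$, $\Lambda=[0,n-1]\setminus A'$ and $D=A'\cup\Lambda$. We take the
sources $(n,d)$ for $d\in D$, and the sinks
\[ (k,k)\ \text{ for } k\in\Lambda,\qquad (0,y)\ \text{ for } y\in J'. \]
This list of sinks has $m=|D|-1$ members.

\smallskip
1. We show that the matrix of path numbers from sources to sinks has rank $m$. Regard a
vector $g$ in its kernel as a virtual free module $\sum_{d\in D}g_d[S(-d)]$, and let
$\psi_a$ be the virtual dimension of $\Psi_a(g)$. For $a\notin A$ we have $\psi_a=0$:
if $R-a<n$ this is the equation of a sink, and otherwise it holds because $R-a\notin D$.
Euler characteristics in Lemma \ref{lem:filt}, with $M=S(-j)$, give
\[ \dim (g)_{R-j}=\sum_{a\in A}T(a,j)\psi_a\qquad(0\le j\le R). \]
So $\psi$ determines $g$. The left side vanishes for $j\in J$, so by hypothesis $\psi$ lies
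in a one-dimensional space. This proves that the rank is $m$.

In particular the sinks are distinct. Let $X$ be the complex of Theorem \ref{thm:paths}.
Its generators have degrees in $D$. Some maximal minor is nonzero, so there is an
$(n,d)$-family for some $d\in D$, and $X\ne0$.

\smallskip
2. We compute the index of a $Q$-family, where $Q=(c,y)$ with $y\ge0$, and either $c=0$ or
$c=\min(y,n)$. For each $k\le n-1$ the vertices $(k,0),\ldots,(k,k)$ lie on distinct
paths. For $k=n-1$ this holds because $[0,n-1]\subseteq D$. If it holds for some $k\ge1$,
the paths through $(k,0),\ldots,(k,k-1)$ can neither end there nor step right. So they
step down, and it holds for $k-1$.

The contribution to the index of a sink $(k,k)$ with $k\ge1$ is therefore the number of
paths meeting row $k$, minus $k+1$. This is $m-k-\#\{k'\in\Lambda:k'>k\}$ if $c\le k$, and
one less if $c>k$. Together these sinks contribute
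\[ \sigma-\#\{k\in\Lambda:1\le k<c\}, \]
where $\sigma$ depends neither on $Q$ nor on the family. A sink in row $0$ contributes $1$ if
$Q$ lies in row $0$ to its right, and $0$ otherwise. Finally $i_0=0$ if $c=0$, and
$i_0=\#\{d\in D:d<y\}$ if $c>0$.

Let $\sigma'=\sigma+1$ if $0\in\Lambda$, and $\sigma'=\sigma$ otherwise. Adding up, the
index is
\begin{align*}
\sigma'+\#\{y'\in J':y'<y\}&\qquad\text{for } Q=(0,y),\\
\sigma'+\#\{y'\in A':y'<y\}&\qquad\text{for } Q=(\min(y,n),y).
\end{align*}
There are no families when $y\in J'$ in the first case, or when $y\notin A'$ in the second.
So we may take $G$ to be $X[-\sigma']$ with the order of the variables reversed.
\end{proof}

\section{The cone of tables}\label{sec:cone}

We arrange the two halves of a table around a circle. The dual complexes then give
inequalities of one uniform shape, and these drive a greedy decomposition.

\subsection{Periodic tables}
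By a \emph{table} we now mean any array $(\beta_{ij},\eta_{ia})$ of rational numbers with
finitely many nonzero entries. Let $N=2R+2$. We identify a table with the function
$\gamma$ on $\ZZ\times\ZZ$ determined by
\[ \gamma(a,i)=\eta_{ia},\qquad \gamma(N-1-j,\ i+R-j)=\beta_{ij}\qquad(a,j\in[0,R]), \]
and by the periodicity $\gamma(a+N,i+R)=\gamma(a,i)$. Define linear forms $v_a$, $a\in\ZZ$,
on $\QQ^{[0,R]}$ by
\[ v_a(b)=\sum_jT(a,j)b_j,\qquad v_{N-1-j}(b)=(-1)^{R-j}b_j\qquad(a,j\in[0,R]), \]
and $v_{a+N}=(-1)^Rv_a$. By \eqref{eq:euler}, the table of a complex of class $b$ satisfies
\begin{equation}\label{eq:chi}
\sum_i(-1)^i\gamma(a,i)=v_a(b)\qquad(a\in\ZZ).
\end{equation}

\begin{definition}
A \emph{staircase} is a strictly increasing sequence $\zeta=(\zeta_i)_{i\in\ZZ}$ of integers
such that $\zeta_{i+R}=\zeta_i+N$, and $v_{\zeta_1},\ldots,v_{\zeta_R}$ are linearly
independent. A position $(a,i)$ is
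\[ \text{\emph{above} $\zeta$ if } a\le\zeta_i,\qquad
\text{\emph{on} $\zeta$ if } \zeta_i<a<\zeta_{i+1},\qquad
\text{\emph{below} $\zeta$ if } a\ge\zeta_{i+1}. \]
\end{definition}

Given a staircase $\zeta$, let $\bfz$ consist of its terms in $[0,R]$. Let $\bfd$ consist of
the $j\in[0,R]$ such that $N-1-j$ is not a term, and define $s$ by $\zeta_s<0\le\zeta_{s+1}$.
Since $\zeta$ has $R$ terms in $[0,N-1]$, the pair $(\bfd,\bfz)$ is a type. The independence
condition says exactly that $\pi(\bfd,\bfz)\ne0$. We put
\[ \pi_\zeta=\pi(\bfd,\bfz)[s]. \]
Every shift of a nonzero pure table has this form.

The table $\pi_\zeta$ is supported on $\zeta$. For the entries $\eta$ this is the definition.
For the entries $\beta$ it holds because the number of terms of $\zeta$ in $[0,N-1-d_t]$ is
$m+(R-d_t)-(m-t)=t+R-d_t$. The class $b$ of $\pi_\zeta$ spans the common kernel of the
forms $v_{\zeta_i}$, and $\pi_\zeta(a,i)=|v_a(b)|$ for $(a,i)$ on $\zeta$. So for such a position
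\begin{equation}\label{eq:indep}
\pi_\zeta(a,i)>0\iff v_a\notin\operatorname{span}(v_{\zeta_1},\ldots,v_{\zeta_R}).
\end{equation}

\subsection{Matchings and inequalities}
Call a sequence $\bfy=(y_0<\cdots<y_{R+1})$ \emph{spanning} if $y_{R+1}<y_0+N$ and the forms
$v_{y_t}$ span the dual of $\QQ^{[0,R]}$. These $R+2$ forms then satisfy a linear relation
which is unique up to a scalar.

\begin{proposition}\label{pro:match}
Let $\bfy$ be spanning. There are integers $w_t\ge0$, not all zero, with
\begin{equation}\label{eq:rel}
\sum_t(-1)^tw_tv_{y_t}=0,
\end{equation}
such that the following holds for the table $\gamma$ of any $F\in\gC_R$. For all $t$ and $i$
take $w_t\gamma(y_t,i)$ tokens labelled $(t,i)$, and call $i-t$ their level. Then the tokens
can be partitioned into pairs $(t,i),(t',i')$ with
\begin{equation}\label{eq:pair}
t<t'\qquad\text{and}\qquad i'-t'=i-t-1 .
\end{equation}
\end{proposition}

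\begin{proof}
It is enough to find $w\ne0$ for which the partitions exist. Then
$\sum(-1)^{i-t}w_t\gamma(y_t,i)=0$, and taking $F=S(-j)$ for $0\le j\le R$ gives
\eqref{eq:rel}.

Replace $\bfy$ by $(y_1,\ldots,y_{R+1},y_0+N)$, and rotate $w$ accordingly. Up to
renumbering, each token $(0,i)$ becomes a token $(R+2,i+R)$, of level $i-2$. Its partner has
level $i-1$, so the pair still satisfies \eqref{eq:pair}, in the opposite order. This step is
reversible. Hence we may assume $\bfy\subseteq[0,N-1]$.

Let $A=\bfy\cap[0,R]=\{y_0,\ldots,y_p\}$ and $J=\{j\in[0,R]:N-1-j\notin\bfy\}$. Then
$|J|=p$, and since $\bfy$ is spanning, Proposition \ref{pro:dual} applies and gives a complex
$G$. For $t\le p$ let $w_t$ be the dimension of the homology of $\Psi_{y_t}(G)$, which lies in
degree $p-t$. For $t>p$ write $y_t=N-1-j$, and let $w_t$ be the dimension of the homology of
$(G)_{R-j}$. This lies in degree
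\begin{equation}\label{eq:deg}
\#\{j'\in J:j'>j\}=p+1-t+R-j .
\end{equation}
A nonzero minimal complex has homology in the lowest degree of a generator, so $w\ne0$.

Extend scalars to $K$, and apply a general linear change of coordinates to $F$. We compute the
homology of $(F\te_SG)_R$ in two ways. Recall what the spectral sequence of a finite
dimensional filtered complex says numerically: its homology is obtained from that of the
graded pieces by cancelling pairs of basis elements in adjacent homological degrees, and the
element of lower degree belongs to a strictly smaller step of the filtration.

\smallskip
1. Filter $F$ by its canonical truncations $\tau_{\ge i}F$. The graded pieces of
$(F\te_SG)_R$ are quasi-isomorphic to the complexes $(H_i(F)\te_SG)_R[i]$. By Lemmas
\ref{lem:koszul} and \ref{lem:filt}, the homology of the $i$'th piece is obtained by
cancellation from the tokens $(t,i)$ with $t\le p$, placed in degree $i-t+p$. The cancelled
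pairs have the form $(t,i),(t+1,i)$.

The spectral sequence of the truncations then cancels pairs $(t,i),(t',i')$ with $i'>i$ and
$i'-t'=i-t-1$. These conditions imply $t'>t$. The tokens with $t\le p$ of level $\ell$ which
remain are $\dim H_{\ell+p}(F\te_SG)_R$ in number.

\smallskip
2. Filter $F$ by the subcomplexes generated in degrees $\le j$. Since $F$ is minimal, the
graded pieces of $(F\te_SG)_R$ are $\bigoplus_i((G)_{R-j}[i])^{\beta_{ij}}$. By \eqref{eq:deg}
their homology is counted by the tokens $(t,i)$ with $t>p$, placed in degree $i-t+p+1$. A
smaller $j$ means a larger $t$, so the cancelled pairs satisfy \eqref{eq:pair}. The tokens with
$t>p$ of level $\ell-1$ which remain are again $\dim H_{\ell+p}(F\te_SG)_R$ in number.

\smallskip
We finish by pairing the tokens of level $\ell$ left in step 1 with the tokens of level
$\ell-1$ left in step 2.
\end{proof}

By \eqref{eq:rel}, $w_t$ is $|\det(v_{y_u})_{u\ne t}|$ up to a common positive factor. For a
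spanning sequence $\bfy$ and $i\in\ZZ$ define
\begin{multline*}
\varphi_{\bfy,i}(\gamma)=w_0\gamma(y_0,i)-w_0\gamma(y_0,i-1)-w_1\gamma(y_1,i)\\
+\sum_{\ell\le-2}(-1)^\ell\sum_{t=0}^{R+1}w_t\gamma(y_t,i+t+\ell).
\end{multline*}

\begin{corollary}\label{cor:ineq}
The table $\gamma$ of a complex in $\gC_R$ satisfies $\varphi_{\bfy,i}(\gamma)\ge0$.
\end{corollary}

\begin{proof}
The functional counts certain tokens, those of level $i+\ell$ having sign $(-1)^\ell$. It
suffices to see that the partner of each token counted negatively is also counted. This is
clear for levels $\le i-3$. The other negative tokens have level $i-1$ and $t\le1$. By
\eqref{eq:pair} the partner of such a token has level $i-2$, or is labelled $(0,i)$. In both
cases it is counted.
\end{proof}

\subsection{The decomposition}
We order staircases termwise.

\begin{theorem}\label{thm:cone}
For a table $\gamma$ the following are equivalent.

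a. A positive multiple of $\gamma$ is the table of a complex in $\gC_R$.

b. All entries of $\gamma$ are nonnegative, and $\varphi_{\bfy,i}(\gamma)\ge0$ for all spanning
$\bfy$ and all $i$.

c. $\gamma=\sum_{u=1}^k\lambda_u\pi_{\zeta^u}$ for some rational $\lambda_u\ge0$ and a chain of
staircases $\zeta^1>\cdots>\zeta^k$.
\end{theorem}

\begin{proof}
Lemma \ref{lem:koszul} (over $K$) and Corollary \ref{cor:ineq} show that a. implies b. Taking
direct sums in Proposition \ref{pro:exist}, we see that c. implies a.

Assume b. We maintain a staircase $\zeta$ and a decomposition $\gamma=\gamma'+\gamma''$ such that:
\begin{itemize}
\item $\gamma'$ is nonnegative and vanishes below $\zeta$;
\item $\gamma''$ is a nonnegative combination of tables $\pi_{\zeta'}$ along a chain of
staircases $\zeta'\ge\zeta$.
\end{itemize}
Note that $\gamma''$ then vanishes above $\zeta$. To start, let $\gamma''=0$ and let $\zeta$ be
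the staircase of $S[s]$ with $s\ll0$.

In each step, transfer from $\gamma'$ to $\gamma''$ the largest multiple of $\pi_\zeta$ which
leaves $\gamma'$ nonnegative. This multiple may be zero. Afterwards there is a position $(a,i)$
on $\zeta$ with $\pi_\zeta(a,i)>0$ and $\gamma'(a,i)=0$. We claim that
\begin{equation}\label{eq:claim}
\gamma'(a',i)=0\qquad\text{for } a<a'<\zeta_{i+1}.
\end{equation}

Let $\bfy=(a,a',\zeta_{i+1},\ldots,\zeta_{i+R})$. This is spanning by \eqref{eq:indep} and because
$\zeta_{i+R}=\zeta_i+N<a+N$. The positions occurring in $\varphi_{\bfy,i}$ are exactly the
positions $(y_t,i')$ which are not above $\zeta$. Hence $\varphi_{\bfy,i}(\gamma'')$ equals the
complete sum $\sum_{t,i'}(-1)^{i'-t-i}w_t\gamma''(y_t,i')$, which is zero by \eqref{eq:chi} and
\eqref{eq:rel}. Furthermore, all positions occurring in $\varphi_{\bfy,i}$ are below $\zeta$,
except $(a,i)$ and $(a',i)$. Therefore
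\[ 0\le\varphi_{\bfy,i}(\gamma)=\varphi_{\bfy,i}(\gamma')
=w_0\gamma'(a,i)-w_1\gamma'(a',i)=-w_1\gamma'(a',i). \]
The forms $v_{y_t}$ with $t\ne1$ are independent, so $w_1>0$. This proves \eqref{eq:claim}.

Now replace $\zeta_{i+1+kR}$ by $a+kN$ for all $k\in\ZZ$. By \eqref{eq:indep} the result is a
staircase. It is smaller than $\zeta$, and by \eqref{eq:claim} the table $\gamma'$ vanishes below
it. This completes the step.

Each step decreases $\zeta_1+\cdots+\zeta_R$, and these $R$ terms differ by less than $N$. So
every $\zeta_i$ tends to $-\infty$. After finitely many steps the whole support of $\gamma$ is
below $\zeta$. Since $0\le\gamma'\le\gamma$, we then have $\gamma'=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The first two assertions follow from Proposition \ref{pro:exist}, Theorem \ref{thm:cone} and
Lemma \ref{lem:bal}. It remains to show that each $\pi_\zeta$ is extremal. Suppose
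$\pi_\zeta=\gamma_1+\gamma_2$ with both summands in the cone. Then $\gamma_1$ is supported on
$\zeta$. By \eqref{eq:chi} its class $b$ is killed by all $v_{\zeta_i}$, and its entries on $\zeta$
are the numbers $|v_a(b)|$. So $\gamma_1$ is a multiple of $\pi_\zeta$.
\end{proof}

\section{Modules over the polynomial ring and the exterior algebra}\label{sec:mod}

Each summand in the decomposition of a table has Betti numbers and Hilbert functions bounded by
a multiple of the given ones. So the vanishing of chosen Betti numbers, and upper bounds on the
Krull dimensions of the homology modules, define faces of the cone. In this section we describe
two such faces.

\subsection{Betti numbers and local cohomology}
Let $F$ be the minimal free resolution of a module $M$, and $F^\vee=\Hom_S(F,S)$, so that
$H_{-i}(F^\vee)=\Ext^i_S(M,S)$. By local duality
\[ \dim H^{n-i}_\mm(M)_j=\dim\Ext^i_S(M,S)_{-j-n}. \]
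The Betti numbers of $M$ determine its Hilbert function. Hence the triple in Theorem B and the data
$(B,H)$ of $F^\vee$ determine each other linearly.

\begin{proof}[Proof of Theorem B]
A free complex $X$ in homological degrees $\le0$ is the dual of a resolution if and only if
\begin{equation}\label{eq:codim}
\codim H_{-i}(X)\ge i\quad\text{for all } i .
\end{equation}
Necessity is the standard bound for the modules $\Ext^i_S(M,S)$. Sufficiency follows from the
spectral sequence $\Ext^p_S(H_{-i}(X),S)\Rightarrow H_{i-p}(X^\vee)$, whose terms with $p<i$ vanish
under \eqref{eq:codim}.

Decompose the table of $F^\vee$ by Theorem A, and let $X$ realize a multiple of a summand
$\pi(\bfd,\bfz)[s]$ of balanced type. Then $X$ lies in degrees $\le0$ and satisfies
\eqref{eq:codim}. So $X^\vee$ is the minimal resolution of a nonzero module. By Lemma
\ref{lem:bal}a. and the syzygy theorem, $s=-m$ and $m\le n$. For $m\le n$, condition \eqref{eq:bal}
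reduces to $d_t\le z_t$.

Conversely, take such a type and let $X$ realize a multiple of $\pi(\bfd,\bfz)[-m]$. For
$1\le i\le m$ we have $\eta_{-i,a}=0$ unless $a<z_{m-i+1}\le R-i+1$. By \eqref{eq:tail},
$H_{-i}(X)$ has dimension at most $n-i$. So $X^\vee$ is the pure resolution of a module.

There are finitely many types, and their tables are extremal by Theorem A.
\end{proof}

Every module has a twist to which Theorem B applies for some $R$. Forgetting the Betti numbers, we get
finite decompositions into explicit tables for the local cohomology of modules of any dimension. The
same follows for cohomology tables of coherent sheaves on $\mathbb P^{n-1}$, since these depend linearly
on the Hilbert function and the local cohomology of a module.

\begin{example}
Let $M$ be the homogeneous coordinate ring of a smooth rational quartic curve in $\mathbb P^3$. Its
dualized resolution, twisted and placed in homological degrees $0,\ldots,3$, is
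\[ S\leftarrow S(-1)^4\leftarrow S(-2)^3\oplus S(-3)\leftarrow S(-5). \]
Here $H_0=\kk$, and $H_1$ has Hilbert function $4j-5$ for $j\ge2$ and vanishes in lower degrees. We
may take $R=5$, so $r=2$. With $\bfz=(1,4,5)$ we find two pure tables:
\begin{center}
\begin{tabular}{c|c|c|c}
$\bfd$ & Betti numbers & $h_0(0)$ & $h_1(j)$, $j\ge2$\\ \hline
$(0,1,2,5)$ & $3,\ 12,\ 11,\ 2$ & $3$ & $9j-11$\\
$(0,1,3,5)$ & $2,\ 8,\ 11,\ 5$ & $2$ & $17j-22$
\end{tabular}
\end{center}
The data of the curve is $\frac3{11}$ times the first plus $\frac1{11}$ times the second.
\end{example}

\begin{remark}\label{rem:triple}
Theorem A also gives the cone of triples $(B,H,C)$ for complexes with homology of finite length, since
then $H$ determines $C$. For arbitrary complexes something new happens. Over $\kk[x_1,x_2]$ the type
$\bfd=(0,1,3,5)$, $\bfz=(1,3,5)$, with $R=6$, is realized by a complex
\[ S\leftarrow S(-1)^2\leftarrow S(-3)^2\leftarrow S(-5)^2 \]
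with homology $\kk$, $\kk(-2)$, $\kk(-4)$, $S(-6)$. Let $F$ be any complex with a positive multiple of this
table. Then $H_{-2}(F^\vee)\cong\Ext^2_S(H_0(F),S)$ is nonzero in degree $-2$. So is $H_{-3}(F^\vee)$, which
has positive rank and is generated in degree $-5$. Hence the cone of all triples is not spanned by triples
in which each of $B$, $H$, $C$ occupies at most one homological position in each degree.
\end{remark}

\subsection{Betti tables over the exterior algebra}
Let $E$ be the exterior algebra on generators $\xi_1,\ldots,\xi_n$ of degree one. Let $W$ be a finitely
generated graded $E$-module, twisted so that it vanishes in negative degrees. The
Bernstein--Gel'fand--Gel'fand correspondence \cite[Section 2]{EFS} attaches to $W$ the complex
$\mathbf L(W)$ with terms $\mathbf L(W)_i=S(-i)\te W_i^*$ and differential $\sum x_k\te\xi_k^{\,*}$, where
$\xi_k^{\,*}$ is the transpose of multiplication by $\xi_k$. Every free complex whose $i$'th term is generated
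in degree $i\ge 0$ has this form, and
\[ \dim\Tor^E_{j-i}(\kk,W)_j=\dim H_i(\mathbf L(W))_j . \]
So the rows of the Betti table of $W$ are the functions $h_i$ of $\mathbf L(W)$.

\begin{theorem}\label{thm:ext}
Up to positive multiples, the Betti tables of such modules $W$ are exactly the finite positive rational
combinations of the arrays $(h_i(j))$ given by the tables
\[ \pi\bigl((s,s+1,\ldots,s+m),\bfz\bigr)[s],\qquad 0\le m\le n,\quad 0\le s<z_1<\cdots<z_m\le R, \]
where $R\ge n$ is arbitrary.
\end{theorem}

\begin{proof}
Apply Theorem A to the face where $\beta_{ij}=0$ for $i\ne j$. By Lemma \ref{lem:bal}a., the shifted tables
of balanced type in this face are those with $d_t=s+t$ and shift $s$. For these, \eqref{eq:bal} says that
$z_1>s$ and $m\le n$.
\end{proof}

When $m<n$ and $z_m\le r$, the corresponding $E$-module has an infinite pure resolution. Its degree sequence
consists of all integers $\ge s$ other than $z_1,\ldots,z_m$.

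\section{Proof of Theorem \ref{thm:paths}}\label{sec:proof}

The complex $X$ will be a weight component of a complex computing the homology of the positive part of a
quantum group. Pieri's rule will move the paths down one row, and Kostant's theorem will end a path at a
sink. In characteristic zero one may take $q=1$ and use ordinary enveloping algebras throughout.

\subsection{The quantum group}
For a finite interval $I\subseteq\ZZ$ let $U_I=U_q(\mathfrak{gl}_I)$, over $K=\kk(q)$. Besides the torus it has
generators $e_t,f_t$ for $\{t-1,t\}\subseteq I$, where $e_t$ has weight $\ep_{t-1}-\ep_t$. Let $\gN_I$ be the
subalgebra generated by the $e_t$. All modules are weight modules (of type $1$), graded by $\ZZ^I$. On a tensor
product,
\begin{equation}\label{eq:coprod}
e_t(v\te v')=e_tv\te v'+q^{\lambda_{t-1}-\lambda_t}\,v\te e_tv'\qquad(v\text{ of weight }\lambda).
\end{equation}
We use two standard facts. They hold in every characteristic, because $q$ is not a root of unity.

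\begin{fact}[\cite{Ya}, \cite{Ja}]\label{fact:pbw}
The algebra $U_I$ has a triangular decomposition, and $\gN_I$ is presented by the quantum Serre relations. The
algebra $\gN_I$ has a filtration whose associated graded ring is a skew polynomial ring on $\binom{|I|}2$ root
vectors, commuting up to powers of $q$. Consequently $\gN_I$ is a noetherian domain, and the trivial module $K$
has a graded resolution of length at most $\binom{|I|}{2}$ by finitely generated free modules.
\end{fact}

\begin{fact}[\cite{APW}, \cite{Ja}, \cite{Do}; see also \cite{AST}]\label{fact:ss}
Finite dimensional $U_I$-modules are semisimple. The simple ones have the same parametrization and the same
characters as the simple rational representations of $GL_{|I|}(\mathbb C)$.
\end{fact}

We call $(\lambda_t+t)_{t\in I}$ the \emph{shifted weight} of a vector of weight $\lambda$. The lowest weight of a
finite dimensional simple module is weakly increasing, so its shifted form is strictly increasing. We regard it as a
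set $\nu$ of $|I|$ integers, and denote the module by $L_I(\nu)$. For empty $I$ this is $K$.

Let $A_I$ have as a basis the monomials $u^\alpha$ in variables $u_t$, $t\in I$. Give $u^\alpha$ the weight
$\alpha$, and put
\[ e_tu^\alpha=[\alpha_t]\,u^{\alpha+\ep_{t-1}-\ep_t},\qquad
f_tu^\alpha=[\alpha_{t-1}]\,u^{\alpha-\ep_{t-1}+\ep_t}, \]
where $[k]=(q^k-q^{-k})/(q-q^{-1})$. This is the sum of the quantum symmetric powers of the vector representation. By
Fact \ref{fact:ss}, Pieri's rule holds:
\begin{equation}\label{eq:pieri}
L_I(\nu)\te A_I\cong\bigoplus_{\nu'}L_I(\nu'),\qquad \nu_t\le\nu'_t<\nu_{t+1}\ \text{ for all } t\in I,
\end{equation}
with no upper bound on the last entry of $\nu'$.

For a subinterval $J\subseteq I$ we regard $\gN_J$ as a quotient of $\gN_I$, sending the other generators to zero. In
this way $A_J$ is an $\gN_I$-module, whose weights have zero coordinates outside $J$.

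\subsection{Kostant's theorem}
We need the quantum form of a case of Kostant's theorem \cite{Ko}. We include a proof valid over $K$, following
Demazure's proof of Bott's theorem \cite{De}.

Let $p$ be an endpoint of $I$, and let $z\in\nu$. Define $\ell_p(\nu,z)$ to be the number of elements of $\nu$ greater
than $z$ if $p=\max I$, and the number smaller than $z$ if $p=\min I$.

\begin{lemma}\label{lem:kostant}
Let $J=I\setminus\{p\}$. Consider the part of $\Tor^{\gN_I}_i(\gN_J,L_I(\nu))$ where the $p$'th coordinate of the shifted
weight is $z$. It is $L_J(\nu\setminus\{z\})$ if $z\in\nu$ and $i=\ell_p(\nu,z)$, and it is zero otherwise.
\end{lemma}

\begin{proof}
Write $\gN=\gN_I$ and $L=L_I(\nu)$.

\smallskip
1. For \emph{any} subinterval $J$, we show that $Y_i=\Tor_i^{\gN}(\gN_J,L)$ is a finite dimensional $U_J$-module. Consider
the subalgebra of $U_I$ generated by $\gN$, the torus, and the $f_t$ of $U_J$. Resolve $L$ by modules over this
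subalgebra which are induced from the torus. By the triangular decomposition they are free over $\gN$. The $f_t$ of $U_J$
commute with the generators of $\gN$ which are sent to zero in $\gN_J$. So applying $\gN_J\te_{\gN}-$ gives a complex of
$U_J$-modules, with homology $Y_i$.

By noetherianity $Y_i$ is finitely generated over $\gN_J$. Thus its weight spaces are finite dimensional, its weights are
bounded below, and the $f_t$ act locally nilpotently.

Let $e$ be a generator of $\gN_J$. The Serre relations give $e^{k+1}e_t\in\gN e^k$ for all $t$ and $k$, so the powers of $e$
form a left Ore set in $\gN$, and likewise in $\gN_J$. Localization is flat and $L[e^{-1}]=0$, so
\[ Y_i[e^{-1}]=\Tor_i^{\gN[e^{-1}]}\bigl(\gN_J[e^{-1}],L[e^{-1}]\bigr)=0 . \]
Hence $e$ also acts locally nilpotently. The set of weights of $Y_i$ is then stable under permutations of $J$. Being bounded
below, it is finite.

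We now use the spectral sequence
\begin{equation}\label{eq:hs}
\Tor_k^{\gN_J}(K,Y_i)\Rightarrow\Tor^{\gN}_{k+i}(K,L).
\end{equation}
Let $\tau_i(\mu)$ be the dimension of $\Tor_i^{\gN}(K,L)$ in shifted weight $\mu$.

\smallskip
2. Take $J=\{t-1,t\}$, so $\gN_J=K[e_t]$. For a finite dimensional simple $U_J$-module, $\Tor_0$ is a line in a shifted weight
$\mu$ with $\mu_{t-1}<\mu_t$, and $\Tor_1$ is a line in the shifted weight $s_t\mu$ obtained by exchanging these two coordinates.
So \eqref{eq:hs} gives, for all $i\in\ZZ$,
\[ \tau_i(\mu)=0\ \text{ if }\mu_{t-1}=\mu_t,\qquad
\tau_{i+1}(s_t\mu)=\tau_i(\mu)\ \text{ if }\mu_{t-1}<\mu_t. \]
If $\mu$ is strictly increasing, reversing it raises the homological degree by $\binom{|I|}2$. By Fact \ref{fact:pbw} we get
$\tau_i(\mu)=0$ for $i>0$. Also $\Tor_0^{\gN}(K,L)$ is the lowest weight line of $L$. Therefore $\tau_i(\mu)=1$ if $\mu$ is an
arrangement of $\nu$ with $i$ inversions, and $\tau_i(\mu)=0$ otherwise.

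\smallskip
3. Take $J=I\setminus\{p\}$, and let $\mu$ be strictly increasing on $J$ with $\mu_p=z$. Apply the conclusion of step 2 to the simple
summands of $Y_i$. In shifted weight $\mu$ only the terms with $k=0$ in \eqref{eq:hs} are nonzero. So the multiplicity of
$L_J(\mu|_J)$ in the relevant part of $Y_i$ is $\tau_i(\mu)$. If $\mu$ is an arrangement of $\nu$, it has $\ell_p(\nu,z)$ inversions,
and the lemma follows.
\end{proof}

Fix integers $z_t$ for $t\in I$. For an $\gN_I$-module $\gM$, let $\Theta_I(\nu,\gM)$ be the part of
$\Tor_\bullet^{\gN_I}(K,L_I(\nu)\te\gM)$ of shifted weight $(z_t)_{t\in I}$. It is a homologically graded vector space.

\begin{corollary}\label{cor:remove}
Let $p$ be an endpoint of $I$ and $J=I\setminus\{p\}$. Suppose all weights of $\gM$ have $p$'th coordinate zero. Then
$\Theta_I(\nu,\gM)=0$ if $z_p\notin\nu$, and otherwise
\[ \Theta_I(\nu,\gM)\cong\Theta_J(\nu\setminus\{z_p\},\gM)\,[\ell_p(\nu,z_p)]. \]
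\end{corollary}

\begin{proof}
The hypothesis implies that $\gN_I$ acts on $\gM$ through $\gN_J$. If $\mathcal F$ is a free $\gN_I$-module on a graded space $W$, then
$\mathcal F\te\gM$ is free on $W\te\gM$, since \eqref{eq:coprod} is triangular with respect to the degree of the first factor. The same
holds over $\gN_J$. So the natural map
\[ \gN_J\te_{\gN_I}(\mathcal F\te\gM)\to(\gN_J\te_{\gN_I}\mathcal F)\te\gM \]
is an isomorphism.

Let $\mathcal F_\bullet$ be a free resolution of $L_I(\nu)$. Then $\Tor^{\gN_I}(K,L_I(\nu)\te\gM)$ is computed by applying
$K\te_{\gN_J}-$ to the complex $(\gN_J\te_{\gN_I}\mathcal F_\bullet)\te\gM$ of free $\gN_J$-modules. By Lemma \ref{lem:kostant}, the
summand of $\gN_J\te_{\gN_I}\mathcal F_\bullet$ with $p$'th shifted coordinate $z_p$ is exact if $z_p\notin\nu$. Otherwise it is
quasi-isomorphic to $L_J(\nu\setminus\{z_p\})[\ell_p(\nu,z_p)]$.
\end{proof}

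\subsection{The complex}
Let sources and sinks be as in Theorem \ref{thm:paths}. Put $\gN=\gN_{[0,m]}$ and $p_i=\#\{t:c_t<i\}$, so that
$0=p_0\le p_1\le\cdots\le p_n=m$. Define the $\gN$-module
\[ \gM=L_{[0,m]}(\{d_0,\ldots,d_m\})\te A_{[0,p_n]}\te A_{[0,p_{n-1}]}\te\cdots\te A_{[0,p_1]}. \]
We call $A_{[0,p_i]}$ the $i$'th factor. Write a basis tensor as $v\te v'$, where $v$ ends with the $i$'th factor and $v'$ is the
tensor of monomials to its right. Let $\delta(v')$ be the total degree of $v'$ in $u_1,\ldots,u_m$. Define
\[ x_i(v\te v')=q^{-\delta(v')}\,u_0v\te v', \]
where $u_0$ multiplies the $i$'th factor.

Multiplication by $u_0$ does not change $\delta$, so the operators $x_i$ commute with each other. They make $\gM$ a free module over
$K[x_1,\ldots,x_n]$, with a basis consisting of the basis tensors which do not involve $u_0$.

The $x_i$ also commute with $\gN$. Indeed $e_t(u_0v)=u_0e_tv$ for all $t$, which settles the case $t\ge2$. For $t=1$, replacing $v$ by
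$u_0v$ multiplies the second term of \eqref{eq:coprod} by $q$. This agrees with the factor coming from
$\delta(e_1v')=\delta(v')-1$.

\begin{proof}[Proof of Theorem \ref{thm:paths}]
Let $\mathcal P_\bullet$ be a finite graded free resolution of $K$ as a right $\gN$-module, as in Fact \ref{fact:pbw}. Let $X$ be the part of
$\mathcal P_\bullet\te_{\gN}\gM$ where the shifted weight has $t$'th coordinate $z_t$ for $1\le t\le m$. We grade $X$ by the $0$'th
coordinate. Fixing the other coordinates bounds the exponents of $u_1,\ldots,u_m$, so $X$ is a bounded complex of finitely generated graded
free $K[x_1,\ldots,x_n]$-modules.

The algebra $\gN$ preserves the polynomial degree in each of the $n$ factors. These degrees give a $\ZZ^n$-grading of $X$ in which $x_i$ has
degree $\ep_i$. Their sum differs from the $0$'th coordinate by a constant, because the weights of $\gN$ have coordinate sum zero. After a
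translation, this grading therefore refines the given one. Finally we split off trivial summands to make $X$ minimal. This does not affect
the homology to be computed.

Fix $Q=(c,j)$ and put $z_0=j$. Then $H_\bullet(X/(x_1,\ldots,x_c)X)_j$ is the part of
$\Tor^{\gN}_\bullet(K,\gM/(x_1,\ldots,x_c)\gM)$ of shifted weight $(z_0,\ldots,z_m)$. Dividing by $x_i$ replaces the $i$'th factor by
$A_{[1,p_i]}$. So this homology is
\[ \Theta_{[0,m]}\bigl(\{d_0,\ldots,d_m\},\
A_{[0,p_n]}\te\cdots\te A_{[0,p_{c+1}]}\te A_{[1,p_c]}\te\cdots\te A_{[1,p_1]}\bigr). \]
We evaluate it by going through the rows $k=n,n-1,\ldots,0$. In row $k$ we perform the following operations on each term
$\Theta_I(\nu,-)$, in this order.

\smallskip
1. If $k<n$, the leftmost remaining factor is the $(k+1)$'st, and it is $A_I$ for the current interval $I$. Absorb it by \eqref{eq:pieri}.
This replaces $\nu$ by each possible $\nu'$.

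2. Remove from $I$ the indices $t$ with $c_t=k$, that is $p_k<t\le p_{k+1}$, in decreasing order. (There are none if $k=n$.) Corollary
\ref{cor:remove} applies, since the remaining factors do not involve these $u_t$. The term survives only if $z_t\in\nu$. Then $z_t$ is
deleted, and the homological degree rises by the number of elements of $\nu$ greater than $z_t$.

3. If $k=c$, remove the index $0$. Corollary \ref{cor:remove} applies, since the remaining factors do not involve $u_0$. The term survives
only if $j\in\nu$. Then $j$ is deleted, and the degree rises by the number of elements of $\nu$ smaller than $j$.

\smallskip
At the end $I$ is empty, and each surviving sequence of choices contributes one copy of $K$.

Read $\nu$ as the set of current columns of the paths. Operation 1 lets each path step down to row $k$, and then run from column $\nu_t$ to
column $\nu'_t$. The inequalities in \eqref{eq:pieri} say exactly that these segments are disjoint. Operations 2 and 3 require a path to end
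at $P_t$ and at $Q$ respectively. Thus the surviving sequences of choices are the $Q$-families. Operation 2 adds $i_t$ to the homological
degree and operation 3 adds $i_0$, so each family contributes in the degree given by its index.
\end{proof}

\end{document}
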